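\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\title[Zero Lyapunov exponents in class $C^{1+\alpha}$]{Genericity of zero Lyapunov exponents for area-preserving maps with H\"older derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Tc}{\mathcal{T}}
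\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\e}{\epsilon}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}

\begin{abstract}
By the theorem of Ma\~n\'e and Bochi, a $C^1$-generic area-preserving diffeomorphism of a closed surface is either Anosov or has zero Lyapunov exponents almost everywhere. It has been an open question whether this dichotomy holds in any regularity above $C^1$. We prove that it holds in the $C^{1+\a}$ closure of the smooth area-preserving diffeomorphisms, for every $0<\a\le 1/100$. In particular, every standard map is a $C^{1+\a}$ limit of maps with zero metric entropy. We lower the entropy by a definite amount with a perturbation supported in one tiny square, using the fact that an orbit leaving a small set stays hyperbolic for a time inversely proportional to its area. This part of the argument works for every $\a<1$.
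\end{abstract}

\maketitle

\section{Introduction and statement of results}

Consider an area-preserving diffeomorphism $f$ of a closed surface $M$. The amount of chaos visible to Lebesgue measure is recorded by the integrated top Lyapunov exponent
\begin{equation}\label{eq:h}
h(f)=\int \lim_{t\to\infty}\frac1t\log\|Df^t\|\,d\Leb=\inf_{q\ge1}\frac1q\int\log\|Df^q\|\,d\Leb .
\end{equation}
When $Df$ is H\"older continuous, $h(f)$ is the metric entropy of $f$ \cite{Pesin77}. It is positive for Anosov maps, and every surface carries smooth maps for which it is positive \cite{Katok79}. A basic problem is to decide whether it is positive for a \emph{typical} non-Anosov map.

In the $C^1$ topology it is not. Ma\~n\'e announced \cite{Mane83}, and Bochi proved \cite{Bochi}, that a $C^1$-generic $f$ is either Anosov or satisfies $h(f)=0$. For the $C^r$ topologies with $r>1$, where Pesin theory applies, the problem has remained open (see \cite[\S1.7]{BT}), with expectations in both directions:
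\begin{itemize}
\item Herman \cite{Herman} asked whether maps of zero entropy are dense in some open set of area-preserving maps.
\item Pesin \cite{Pesin07} conjectured that near a nonuniformly hyperbolic map, a $C^{1+\a}$-generic map has nonzero exponents on a set of positive volume.
\end{itemize}

\medskip
\noindent{\it Difficulties above $C^1$.}

The $C^1$ proof destroys expansion by sending the unstable direction onto the stable one. It does so by rotating a large number of discs, each so small that a long piece of the dynamics is linear on it. This is affordable because the $C^1$ size of a rotation does not depend on the radius of the disc. In the $C^{1+\a}$ norm, a rotation by an angle $a$ on a disc of radius $r$ costs $ar^{-\a}$, so the construction fails for every $\a>0$. The linear analogue of the problem even points the other way: over a hyperbolic base, typical H\"older cocycles have nonzero exponents \cite{Viana}.

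\medskip
\noindent{\it Results of this paper.}

We prove the Ma\~n\'e--Bochi dichotomy in class $C^{1+\a}$ for small $\a>0$ (Theorem \ref{thm:A}).

One step of our proof resembles the way Blumenthal \cite{Blumenthal} controls compositions of standard maps. There, expansion is lost only in thin critical strips. Since area is preserved, the chance of meeting a strip within $N$ steps is at most the sum of $N$ areas. Most of a horizontal curve therefore evolves hyperbolically until this sum becomes of order one. In \cite{Blumenthal} the strips shrink with time and the sum converges, so that hyperbolicity survives forever.

We use a similar count to the opposite end. We insert an artificial critical region $U$ into a map of positive entropy. By the count, most orbits through $U$ are hyperbolic for $N\approx1/\Leb(U)$ steps before and after the visit. If the perturbation in $U$ makes these two stretches cancel, the entropy drops by about $N\cdot\Leb(U)$, \emph{which does not tend to zero as $U$ shrinks}. Thus one square replaces Bochi's many discs.

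The square must lie where the stable and unstable directions are already very close, that is, near a homoclinic tangency. It cannot be so small that the dynamics is linear on it for $N$ steps. Instead we use the fact that the two direction fields are almost Lipschitz, and match them on most of $U$ by a construction of Lusin type. This gives Theorem \ref{thm:B}, valid for all $\a<1$. The tangencies are supplied by Theorem \ref{thm:C}, which is the only place where $\a$ has to be small.

\medskip
\noindent{\it Related prior work.}

For $C^1$-generic dichotomies in higher dimension, see \cite{BV,ACW}. Discontinuity of exponents above $C^1$ is known for H\"older linear cocycles \cite{BoV} and for the center exponents of some partially hyperbolic maps \cite{LMY}. On surfaces, Berger and Turaev \cite{BT} showed that a map with an elliptic point is a $C^\infty$ limit of maps with positive entropy. As they point out, this does not decide the generic behavior.

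Positivity of the entropy of the standard map at large parameters was proved recently by OpenAI \cite{OpenAI} and made quantitative by Slijep\v{c}evi\'c \cite{Slij}. A main step in both papers is that two long hyperbolic stretches cancel only with exponentially small probability. Our perturbations are designed to make such cancellations frequent.

Several of our ingredients come from elsewhere. The exchange of the stable and unstable directions, and its combination with semicontinuity, are due to Ma\~n\'e and Bochi. The lemma in the Appendix is an area-preserving version of the constructions of functions with prescribed gradient by Alberti \cite{Alberti} and Balogh \cite{Balogh}. The critical indices of \S\ref{sec:tangency} are a quantitative form of the failure of Ma\~n\'e's quasi-Anosov condition \cite{Mane77}; compare \cite{PRH}. For the creation of tangencies in the $C^1$ topology, see \cite{PS,Gourmelon}.

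\subsection{Statement of results}

\subsubsection*{Setting}

Let $M$ be a closed, connected, oriented Riemannian surface of area $1$. All diffeomorphisms preserve its area form. For $\a\in(0,1)$, let $\Dc^\a$ be the closure of the $C^\infty$ diffeomorphisms in the space of $C^{1+\a}$ diffeomorphisms, with the $C^{1+\a}$ topology. This is a separable Baire space. By \eqref{eq:h}, the function $h$ is upper semicontinuous on it.

A \emph{saddle} is a hyperbolic periodic point $p$, and $\Oc_p$ denotes its orbit. A \emph{homoclinic point} of $p$ is a point of $W^u(\Oc_p)\cap W^s(\Oc_p)\setminus\Oc_p$. It is a \emph{tangency} if the intersection is not transverse. The \emph{homoclinic class} $H(p)$ is the closure of the union of $\Oc_p$ and the transverse homoclinic points. The continuation of $p$ for nearby maps is again written $p$.

\subsubsection*{Results}

\begin{thmA}\label{thm:A}
Let $0<\a\le1/100$. There is a residual subset of $\Dc^\a$ in which every map is either Anosov or has zero Lyapunov exponents Lebesgue almost everywhere.
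\end{thmA}

\begin{exam}
If $M$ is not the torus, it has no Anosov maps, so $h=0$ generically in all of $\Dc^\a$. This includes neighborhoods of Katok's smooth nonuniformly hyperbolic Bernoulli maps \cite{Katok79}. In the spaces $\Dc^\a$ with $\a\le1/100$, Herman's question thus has a positive answer and Pesin's conjecture fails.
\end{exam}

\begin{exam}
The standard map $(x,y)\mapsto(2x-y+k\sin2\pi x,\,x)$ of $\T^2$ is not homotopic to an Anosov map. For every $k$ it is therefore a $C^{1+\a}$ limit of maps with $h=0$. By semicontinuity it is also a $C^{1+\a}$ limit of $C^\infty$ maps whose entropies tend to $0$. Its own entropy is $\log k+O(1)$ for large $k$ \cite{Slij}.
\end{exam}

A \emph{Pesin component} of $f$ is an invariant set $\Lambda$ of positive area on which $f$ is ergodic with a positive Lyapunov exponent. A saddle $p$ is \emph{related} to $\Lambda$ if, for almost every $z\in\Lambda$, the manifold $W^s(z)$ has a transverse intersection with $W^u(\Oc_p)$ and $W^u(z)$ has one with $W^s(\Oc_p)$. Our second result says that generically these components keep away from tangencies.

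\begin{thmA}\label{thm:B}
Let $0<\a<1$. For $f$ in a residual subset of $\Dc^\a$ the following holds. If a saddle $p$ is related to a Pesin component of $f$, then $f$ has a neighborhood in $\Dc^\a$ in which no smooth map has a homoclinic tangency for $p$.
\end{thmA}

The third result produces tangencies.

\begin{thmA}\label{thm:C}
Let $0<\a\le1/100$. Let $f$ be smooth, and let $p$ be a saddle such that $H(p)$ is not uniformly hyperbolic. Then $f$ is a $C^{1+\a}$ limit of smooth maps with a homoclinic tangency for $p$.
\end{thmA}

\begin{rmk}
The value $1/100$ is not optimized. Our proof gives Theorem \ref{thm:A} for every $\a<1$ for which the conclusion of Theorem \ref{thm:C} holds. We make no claim in class $C^2$, nor about generic elements of the nonseparable space of all $C^{1+\a}$ maps, in which smooth maps are not dense.
\end{rmk}

\subsubsection*{Plan for the paper}

In \S\ref{sec:hyp} we recall what is needed from Pesin theory and estimate how long stable leaves avoid a small ball. In \S\ref{sec:finite} we construct the critical square. In \S\ref{sec:drop} we perturb inside it and prove Theorem \ref{thm:B}. Theorem \ref{thm:C} is proved in \S\ref{sec:tangency}, which can be read on its own. Theorem \ref{thm:A} is deduced in \S\ref{sec:final}.

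\subsubsection*{Notation and conventions}

The letters $c,C$ denote positive constants. They may depend on the unperturbed map and on the objects fixed with it, but not on the large parameters $L$ of \S\ref{sec:finite} and $n$ of \S\ref{sec:tangency}. Tangent spaces at nearby points are identified by parallel transport, and $J$ is rotation by a right angle. The length of a subset $K$ of a line is $|K|$. We often use that $\|A\|=\|A^{-1}\|\ge1$ for a linear map of determinant one between Euclidean planes.

\section{Hyperbolicity on a Pesin component}\label{sec:hyp}

In \S\ref{subsec:leaves} we place a family of stable leaves of positive measure next to a saddle. In \S\ref{subsec:avoid} we show that most of these leaves avoid any given small ball for a long time.

\subsection{Uniformity sets and stable leaves}\label{subsec:leaves}

We use the following facts about a $C^{1+\a}$ area-preserving diffeomorphism $f$.

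\begin{itemize}
\item[(P1)] If $h(f)>0$, then $f$ has a Pesin component \cite{Pesin77,BP}.
\item[(P2)] Each Pesin component $\Lambda$ is related to a saddle $p$ such that $\Lambda\subset H(p)$ up to a null set (\cite{Katok80}; see also \cite[\S2]{BCS}).
\item[(P3)] Let $\Lambda$ be a Pesin component with exponent $\chi$, and let $\e>0$. Almost all of $\Lambda$ is covered by countably many compact \emph{uniformity sets}. On each of them the local stable manifolds have uniform size and vary continuously in the $C^1$ topology. For $w$ in such a manifold $W$ and $0\le s\le t$,
\begin{equation}\label{eq:pesin}
\|Df^{t-s}(f^sw)\|\le Ce^{\chi(t-s)+\e t},\qquad \|Df^t|_{T_wW}\|\le Ce^{-\chi t+\e t}.
\end{equation}
The holonomy along these manifolds between two transversals is absolutely continuous. Its Jacobian tends to $1$ uniformly as the transversals approach each other in $C^1$ \cite{BP}.
\item[(P4)] Let $p$ be a saddle and let $P$ be twice its period. There are coordinates $(X,Y)\in[-1,1]^2$ around $p$, with H\"older continuous derivative, in which $f^P(X,Y)=(\lambda X,\lambda^{-1}Y)$ with $\lambda>1$ \cite{Newhouse}.
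\end{itemize}

\medskip
{\it For the rest of \S\ref{sec:hyp}, we fix a Pesin component $\Lambda$ with exponent $\chi$, a saddle $p$ related to it, the coordinates of (P4), and $\e\in(0,\chi/2)$.}

\begin{lem}\label{lem:leaves}
There are a compact set $K\subset(-1,1)\setminus\{0\}$ with $|K|>0$ and disjoint stable arcs $W(\xi)$, $\xi\in K$, of uniform size, with the following properties. The arc $W(\xi)$ crosses the $X$-axis at $(\xi,0)$, uniformly transversally. The arcs satisfy \eqref{eq:pesin} and the holonomy statement in (P3).
\end{lem}

\begin{proof}
Take a uniformity set of positive area, and replace it by the support of the area restricted to it. Almost every point $z$ of this set returns to it infinitely often, and $W^s(z)$ meets $W^u(\Oc_p)$ transversally. At a late return, the image of the intersection point lies in the interior of the local stable manifold of the image of $z$. The local stable manifolds of nearby points of the set then cross the same arc of $W^u(\Oc_p)$ transversally. Their union has positive area, so by absolute continuity they meet this arc in a set of positive length. A fixed negative iterate carries the arc into the $X$-axis. Apply it, and shorten the leaves.
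\end{proof}

\subsection{Avoiding a small ball}\label{subsec:avoid}

The next lemma resembles the count in \cite[\S2]{Blumenthal}. It needs no information on the rate of mixing.

\begin{lem}\label{lem:avoid}
Let $B\subset M$ be any ball of radius $r$, and let $0\le t_1\le T$. Then the set
\[
K'=\{\xi\in K: f^tW(\xi)\cap B\neq\emptyset\text{ for some }t_1\le t\le T\}
\]
satisfies $|K'|\le C\big((T+1)r^2+e^{-\chi t_1}\big)$.
\end{lem}

\begin{proof}
By \eqref{eq:pesin}, the arc $f^tW(\xi)$ has length at most $Ce^{-\chi t/2}$. If it meets $B$, it lies in the concentric ball $B_t$ of radius $r+Ce^{-\chi t/2}$. Apply the holonomy bound to the lines $Y=\mathrm{const}$ near the axis, and then use Fubini's theorem and the invariance of area:
\[
c|K'|\le\Leb\bigcup_{\xi\in K'}W(\xi)\le\sum_{t=t_1}^T\Leb(f^{-t}B_t)\le C\sum_{t=t_1}^T(r^2+e^{-\chi t}).\qedhere
\]
\end{proof}

\section{Finite-time estimates near a tangency}\label{sec:finite}

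A generic map has no tangencies. However, a generic limit of tangencies is approximated by them extremely well at a sparse sequence of scales. We formulate this in \S\ref{subsec:bands}. In \S\ref{subsec:square} we construct a critical square at each of these scales.

\subsection{Bands}\label{subsec:bands}

\begin{defn}\label{defn:band}
Let $L$ be a positive integer and put $\theta=e^{-L^2}$. A saddle $p$ of $f$ has an \emph{$L$-band} if the following hold.
\begin{itemize}
\item[(B1)] There is a smooth $\tilde f$ with $\|\tilde f^{\pm1}\|_{C^2}<L$ and $d_{C^1}(f^{\pm1},\tilde f^{\pm1})<\exp(-\theta^{-4})$.
\item[(B2)] There is a smooth area-preserving chart $(x,y)\in[-2/L,2/L]^2$, which is $2$-bi-Lipschitz and has $C^2$ norm at most $L$. In this chart, two arcs $\gamma^+\subset W^s(\Oc_p)$ and $\gamma^-\subset W^u(\Oc_p)$ are the graphs over $[-1/L,1/L]$ of functions $\psi^\pm$ with
\[
\|\psi^+\|_{C^1}<\theta^2,\qquad\|\psi^--\theta x\|_{C^1}<\theta^2 .
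\]
\item[(B3)] The arcs $f^{L}\gamma^+$ and $f^{-L}\gamma^-$ lie in the open local stable and unstable manifolds of $\Oc_p$ of radius $1/L$. The sets $\bigcup_{t\ge1}f^{\pm t}\gamma^\pm$ are at distance greater than $1/L$ from $\gamma^+\cup\gamma^-$.
\end{itemize}
\end{defn}

Compact pieces of invariant manifolds vary continuously, so having an $L$-band is an open condition in $\Dc^\a$.

\begin{lem}\label{lem:bandsDense}
Let $\a<1$, and let $f$ be smooth with a homoclinic tangency for $p$. For every $L_0$, there are maps arbitrarily close to $f$ in $\Dc^\a$ for which $p$ has an $L$-band with $L\ge L_0$.
\end{lem}

\begin{proof}
Take an area-preserving chart centered at the tangency point and isometric there, in which the stable arc is $\{y=0\}$. The unstable arc is the graph of a function $\psi(x)=O(x^2)$. For small $s$, consider the pieces of these arcs over $|x|\le s$. The forward iterates of the stable piece and the backward iterates of the unstable piece avoid the ball of radius $10s$.

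Cut off the Hamiltonian $\int_0^x(\psi(u)-\theta u)\,du$ at scale $s$. Its time-one map $\phi$ is supported in the ball of radius $5s$ and equals $(x,y)\mapsto(x,y-\psi(x)+\theta x)$ on the unstable piece. For $\theta\le s$ we have $\|D\phi-I\|\le Cs$ and $\|D^2\phi\|\le C$, so $\|\phi-\Id\|_{C^{1+\a}}\le Cs^{1-\a}$. For the smooth map $\phi\circ f$, the two pieces become segments of the lines $y=0$ and $y=\theta x$. With $s$ fixed, (B1)--(B3) hold for all large $L$.
\end{proof}

\subsection{The critical square}\label{subsec:square}

\begin{prop}\label{prop:square}
Let $f\in\Dc^\a$ and $\b\in(0,1)$. Suppose that a saddle $p$ is related to a Pesin component with exponent $\chi$, and has an $L$-band for infinitely many $L$. Then there is $\sigma>0$ such that the following holds for all large such $L$.

The chart of the band contains a square $U$ of side $\delta$, with $\delta\to0$ as $L\to\infty$. There are sets $U^\pm\subset U$ of area at least $0.9\,\delta^2$ and functions $\vartheta^\pm:U\to\R$ with the following properties, where $N=\lfloor\sigma\delta^{-2}\rfloor$.
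\begin{itemize}
\item[(a)] $f^{\pm t}z\notin U$ for $z\in U^\pm$ and $1\le t\le2N$.
\item[(b)] Let $z\in U^\pm$, and let $e$ be a unit vector at $z$ whose angle with the $x$-axis in the chart is $\vartheta^\pm(z)$. Then
\[
\|Df^{\pm N}(z)\|\le e^{1.1\chi N},\qquad|Df^{\pm N}(z)e|\le e^{-0.9\chi N}.
\]
\item[(c)] $|\vartheta^\pm|\le\delta^\b$, and $|\vartheta^\pm(z)-\vartheta^\pm(w)|\le|z-w|^\b$ for all $z,w\in U$.
\end{itemize}
\end{prop}

The proof takes up the rest of \S\ref{sec:finite}. All $o(1)$ terms refer to $L\to\infty$. Note that $C^L=\theta^{-o(1)}$ for every constant $C$. With $\lambda$ and $P$ as in (P4), set
\[
\chi_p=P^{-1}\log\lambda,\qquad\chi_*=\min\{\chi,\chi_p\},\qquad\e=(1-\b)\chi_*/100 .
\]

\subsubsection{Choice of the square}

Apply Lemma \ref{lem:leaves} to $f$ and to $f^{-1}$. This gives a set $K^+$ in the $X$-axis and a set $K^-$ in the $Y$-axis. Choose density points $\xi^\pm\in K^\pm$. Fix $\rho>0$ so small that every interval centered at $\xi^\pm$ of length at most $5\lambda\rho$ lies in $(-1,1)$ and has $99\%$ of its length in $K^\pm$. These choices do not depend on $L$.

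By (B3), there are $n^\pm\in[L,L+P]$ such that $f^{n^+}\gamma^+$ lies in the $Y$-axis and $f^{-n^-}\gamma^-$ lies in the $X$-axis. Put
\[
X^+=X\circ f^{n^+},\qquad X^-=Y\circ f^{-n^-},\qquad\ell=e^{-L^{3/2}} .
\]
The function $X^\pm$ is defined on the square $[-\ell,\ell]^2$ of the chart of the band, and vanishes on $\gamma^\pm$. Its gradient has size between $C^{-L}$ and $C^L$, and is H\"older with a fixed exponent and constant $C^L$. So there are numbers $a^\pm$ with $C^{-L}\le|a^\pm|\le C^L$ such that, on this square,
\begin{equation}\label{eq:affine}
\partial_yX^\pm=(1+o(1))\,a^\pm,\qquad X^\pm(x,y)=(1+o(1))\,a^\pm\big(y-\psi^\pm(x)\big).
\end{equation}
Choose integers $k^\pm$ such that the numbers $y^\pm=\lambda^{-k^\pm}\xi^\pm/a^\pm$ satisfy
\[
\ell\theta/(4\lambda)\le|y^\pm|\le\ell\theta/4 .
\]
Then $\lambda^{k^\pm}=\theta^{-1+o(1)}$. Define $(x_0,y_0)$ by $y_0=y^+$ and $y_0-\theta x_0=y^-$, so that $|x_0|\le\ell/2$. Let $U$ be the coordinate square with center $(x_0,y_0)$ and side
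\[
\delta=\rho\,\ell\,\theta=\theta^{1+o(1)} .
\]

Let $I$ be a vertical segment crossing $U$. By \eqref{eq:affine} and (B2), the function $\lambda^{k^\pm}X^\pm$ maps $I$, with distortion $1+o(1)$, onto an interval centered at $\xi^\pm+o(1)$. The length of this interval lies between $3\rho|\xi^\pm|$ and $5\lambda\rho$.

From here on the two signs are treated alike. We consider the sign $+$ and drop it from $K,\xi,n,k$. Put $m=n+Pk$, so that $m=O(L^2)$. The curve $f^mI$ is horizontal: in the coordinates $(X,Y)$ it is a graph over the interval above, with height at most $\lambda^{-k}$ and slope at most $C^L\lambda^{-2k}$. By the holonomy statement in (P3), at least $98\%$ of $I$ is mapped by $f^m$ into the leaves of Lemma \ref{lem:leaves}.

\subsubsection{Proof of Proposition \ref{prop:square}(a)}

We distinguish three ranges of times.

\smallskip
\noindent{\it Late times.} The square $U$ lies in a ball of radius $2\delta$. Apply Lemma \ref{lem:avoid} to this ball with $T=2N$. We can fix $t_1$ and $\sigma$, independently of $L$, so that $|K'|\le\rho|\xi|/100$ for large $L$. Discarding the leaves through $K'$ removes at most $1\%$ of $I$. The remaining points avoid $U$ at all times $m+t_1\le t\le2N$.

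\smallskip
\noindent{\it Intermediate times.} For $n+Pk/2\le t\le m+t_1$, the map $f^t$ expands all distances in $I$ by at least $C^{-L}\lambda^{k/2}\ge\theta^{-1/3}$. So the proportion of $I$ that it sends into $U$ is $O(\theta^{1/3})$. There are $O(L^2)$ such times, and we discard a proportion $o(1)$ of $I$.

\smallskip
\noindent{\it Early times.} The square $U$ is within $\theta$ of $\gamma^+$. For $1\le t\le n+Pk/2$, the set $f^tU$ is therefore within $C^L\lambda^{k/2}\theta\le\theta^{1/3}$ of $f^t\gamma^+$. By (B3) it is disjoint from $U$.

\smallskip
Let $U^+$ be the set of points of $U$ that are mapped into the leaves by $f^m$ and were not discarded. It satisfies (a), and $\Leb(U^+)\ge0.9\,\delta^2$ by Fubini's theorem.

\subsubsection{Proof of Proposition \ref{prop:square}(b) and (c)}

For $z\in U^+$, let $e(z)$ be a unit vector whose image under $Df^m$ is tangent to the leaf through $f^mz$. Put
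\[
\tau_t=\chi_p\min\{t,m\}+\chi\max\{t-m,0\}.
\]
Using (P4) between the times $n$ and $m$, and \eqref{eq:pesin} afterwards, we get for $0\le s\le t$
\begin{equation}\label{eq:rates}
\|Df^{t-s}(f^sz)\|\le C^Le^{\tau_t-\tau_s+\e t},\qquad|Df^t(z)e(z)|\le C^Le^{-\tau_t+\e t}.
\end{equation}
For $t\le m$, the same bounds hold at points $z\in\gamma^+$, with $e(z)$ the unit tangent of $\gamma^+$. Set $r_0=\exp(-\theta^{-3})$.

\begin{lem}\label{lem:holder}
Let $r_0\le r\le\theta$, and let $z,w\in U^+$ satisfy $\dist(z,w)\le r$. For large $L$,
\[
|e(z)\wedge e(w)|\le r^{(1+\b)/2}.
\]
For $r=\theta$, this also holds when $w\in\gamma^+$.
\end{lem}

\begin{proof}
Let $t$ be the first time with $e^{\tau_t}\ge r^{-1/2}$. Then $e^{\tau_t}\le Cr^{-1/2}$ and $t\le1+|\log r|/(2\chi_*)$. If $r=\theta$, then $t\le m$. Let $Q=C^Le^{\e t}$ be the factor in \eqref{eq:rates}. By the choice of $\e$, we have $Q\le r^{-(1-\b)/50}$.

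By (B1), any two points at distance at most $u$, where $u\ge r_0$, have derivatives differing by at most $CLu$. We claim that
\begin{equation}\label{eq:separation}
\dist(f^sz,f^sw)\le2Qe^{\tau_s}r\qquad(0\le s\le t).
\end{equation}
Assume this at the times before $s$, and linearize along the orbit of $z$. The linear term is at most $Qe^{\tau_s}r$. The nonlinear errors contribute at most
\[
\sum_{l<s}Qe^{\tau_s-\tau_l}\cdot CL\,(Qe^{\tau_l}r)^2\le Qe^{\tau_s}r\cdot CtLQ^2r^{1/2}.
\]
The last factor tends to zero, which proves \eqref{eq:separation} by induction.

Now write $Df^t(w)-Df^t(z)$ as a telescoping sum and apply it to $e(z)$. By \eqref{eq:rates} and \eqref{eq:separation},
\[
|Df^t(w)e(z)|\le Qe^{-\tau_t}+\sum_{s<t}Qe^{\tau_t-\tau_s}\cdot CLQe^{\tau_s}r\cdot Qe^{-\tau_s}\le CLQ^3r^{1/2}.
\]
Also $|Df^t(w)e(w)|\le Qr^{1/2}$. Since $Df^t(w)$ preserves area, $|e(z)\wedge e(w)|\le CLQ^4r$. This is at most $r^{(1+\b)/2}$ for large $L$.
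\end{proof}

Let $\vartheta_0(z)\in(-\pi/2,\pi/2]$ be the angle of the line of $e(z)$ in the chart. The arcs $\gamma^\pm$ have slope $O(\theta)$, and $\delta=\theta^{1+o(1)}$. So Lemma \ref{lem:holder} gives, on $U^+$,
\[
|\vartheta_0|\le\delta^\b,\qquad|\vartheta_0(z)-\vartheta_0(w)|\le|z-w|^\b+r_0^\b .
\]
Define $\vartheta^+(z)=\inf_{w\in U^+}\big(\vartheta_0(w)+|z-w|^\b\big)$, truncated to $[-\delta^\b,\delta^\b]$. This function satisfies (c), and it differs from $\vartheta_0$ by at most $r_0^\b$ on $U^+$.

Finally $N=\theta^{-2+o(1)}$. Hence $L+m=o(N)$, and $r_0^\b$ is smaller than $e^{-3\chi N}$ for large $L$. Item (b) follows from \eqref{eq:rates} with $t=N$, because $\e\le\chi/100$. This proves Proposition \ref{prop:square}. \qed

\section{Loss of entropy}\label{sec:drop}

We now perturb inside the critical square. The resulting drop of $h$ is estimated in \S\ref{subsec:cancel}, and Theorem \ref{thm:B} follows in \S\ref{subsec:proofB}.

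\subsection{Cancellation in the square}\label{subsec:cancel}

\begin{prop}\label{prop:drop}
Let $0<\a<1$ and $f\in\Dc^\a$. Suppose that a saddle related to a Pesin component of $f$ has an $L$-band for infinitely many $L$. Then $h:\Dc^\a\to\R$ is discontinuous at $f$.
\end{prop}

\begin{proof}
Fix $\b\in(\a,1)$ and apply Proposition \ref{prop:square}. By Lemma \ref{lem:lusin} in the Appendix, there is a smooth area-preserving $\phi$, supported in the interior of $U$, with the following property. On a set $E\subset U$ of area at least $0.9\,\delta^2$, the derivative $D\phi(z)$ sends the direction $\vartheta^-(z)$ to within $e^{-3\chi N}$ of the direction $\vartheta^+(\phi z)$. Allowing for the chart, $\|\phi-\Id\|_{C^{1+\a}}\le CL\delta^{\b-\a}$, which tends to $0$.

Thus $\phi\circ f\to f$ in $\Dc^\a$. This map is conjugate by $\phi$ to $g=f\circ\phi$, so it suffices to estimate $h(g)$. Put
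\[
G=E\cap U^-\cap\phi^{-1}(U^+),\qquad\text{so that}\quad\Leb(G)\ge0.7\,\delta^2 .
\]

\smallskip
\noindent{\it One visit to $G$.} Let $z\in G$. By Proposition \ref{prop:square}(a), we have $g^{-t}z=f^{-t}z$ and $g^tz=f^t\phi z$ for $1\le t\le2N$, and these points lie outside $U$. Set
\[
A=Dg^N(g^{-N}z)=Df^{-N}(z)^{-1},\qquad B=Dg^N(z)=Df^N(\phi z)\,D\phi(z).
\]
Let $e$ be a unit vector at $z$ in the direction $\vartheta^-(z)$. By Proposition \ref{prop:square}(b),
\[
\|A\|,\|B\|\le Ce^{1.1\chi N},\qquad|A^{-1}e|,\ |Be|\le Ce^{-0.9\chi N}.
\]
For a unit vector $v$, write $Av=ae+bJe$. Then $|a|\le\|A\|$ and $|b|=|e\wedge Av|\le|A^{-1}e|$. Therefore
\begin{equation}\label{eq:cancel}
\|BA\|\le Ce^{0.2\chi N},\qquad\text{whereas}\qquad\|A\|\,\|B\|\ge ce^{1.8\chi N}.
\end{equation}

\smallskip
\noindent{\it Summing over visits.} Fix $q\ge1$ and let $\Phi=\frac1q\log\|Dg^q\|\ge0$. Cut an orbit segment into blocks of length $q$, and average over the $q$ possible offsets. This gives
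\begin{equation}\label{eq:blocks}
\log\|Dg^t(w)\|\le\sum_{i=0}^{t-1}\Phi(g^iw)+C_q\qquad(w\in M,\ t\ge0),
\end{equation}
with $C_q$ independent of $L$.

Given $w$ and a large $T$, let $V(w)$ be the number of times $j\in[N,T-N]$ with $g^jw\in G$. These times are more than $2N$ apart, so the windows $[j-N,j+N)$ are disjoint. By \eqref{eq:cancel} and \eqref{eq:blocks}, the sum of $\Phi$ over a window is at least $1.8\chi N-2C_q-C$. The logarithm of the norm of the derivative across it is at most $0.2\chi N+C$. Apply \eqref{eq:blocks} to the gaps between the windows. For large $L$ we obtain
\[
\log\|Dg^T(w)\|\le\sum_{i=0}^{T-1}\Phi(g^iw)-\chi N\,V(w)+C_q .
\]
Integrate, divide by $T$, and let $T\to\infty$:
\[
h(g)\le\frac1q\int\log\|Dg^q\|\,d\Leb-\chi N\Leb(G).
\]
Now let $L\to\infty$, and then take the infimum over $q$. Since $N\delta^2\to\sigma$, we conclude that $\limsup h(g)\le h(f)-0.7\,\chi\sigma$.
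\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}\label{subsec:proofB}

By separability, there are countably many open sets $\Uc_i\subset\Dc^\a$, each carrying a continuously varying saddle $p_i$, such that every saddle of every map occurs in one of these families. Let $\Tc_i$ be the closure in $\Uc_i$ of the smooth maps with a homoclinic tangency for $p_i$.

For each $L_0$, the maps for which $p_i$ has an $L$-band with some $L\ge L_0$ form an open set. By Lemma \ref{lem:bandsDense}, its closure contains $\Tc_i$. So, outside a meager subset of $\Dc^\a$, every $f\in\Tc_i$ has $L$-bands for $p_i$ with infinitely many $L$.

Since $h$ is upper semicontinuous, its discontinuity points also form a meager set. Let $f$ lie outside all these meager sets, and suppose that $p_i$ is related to a Pesin component of $f$. Proposition \ref{prop:drop} shows that $f\notin\Tc_i$. \qed

\section{Creation of homoclinic tangencies}\label{sec:tangency}

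Here we prove Theorem \ref{thm:C}. In \S\ref{subsec:critical} we measure the weakness of the hyperbolicity of an orbit by a number $n$. In \S\ref{subsec:isolate} we shorten a weak homoclinic orbit until its weak part is isolated at a scale polynomial in $n$. In \S\ref{subsec:proofC} we create a tangency by changing the derivative by $O(n^{-1/2})$ along that part.

\medskip
{\it Throughout \S\ref{sec:tangency}, the map $f$ is smooth and $H(p)$ is not uniformly hyperbolic. We assume that all homoclinic points of $p$ are transverse, since otherwise there is nothing to prove.}

\subsection{Critical indices}\label{subsec:critical}

Let $(x_k)_{k\in\Z}$ be an $\eta$-pseudo-orbit, meaning that $\dist(fx_k,x_{k+1})\le\eta$, with $\eta$ small. Let $A_k:T_{x_k}M\to T_{x_{k+1}}M$ be $Df(x_k)$ followed by parallel transport. A \emph{solution} is a nonzero sequence with $v_{k+1}=A_kv_k$. Given a solution, put $v_k^*=Jv_k/|v_k|^2$. Since $\det A_k=1$,
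\begin{equation}\label{eq:triangular}
A_kv_k^*=v_{k+1}^*+c_kv_{k+1},\qquad|c_k|\le C|v_k|^{-2}.
\end{equation}

\begin{defn}
For $n\ge1$, an index $j$ is \emph{$n$-critical} if there are a solution with $|v_j|=1$ and indices $a<j<b$ such that
\[
|v_k|\le2+\frac1n\quad(a\le k\le b),\qquad\sum_{a\le k<j}|v_k|^{-2}\ge n,\qquad\sum_{j<k\le b}|v_k|^{-2}\ge n .
\]
For a given solution we take $[a,b]$ as short as possible, and call it the \emph{window}.
\end{defn}

Note that $j-a$ and $b-j$ are at least $c\log n$ for large $n$. Hence any limit of $n$-critical points of true orbits, with $n\to\infty$, carries a bounded solution. Such a limit cannot lie in a hyperbolic set.

The first lemma says that criticality is stable at a polynomial scale.

\begin{lem}\label{lem:stable}
Let $n$ be large and $\eta\le n^{-6}$. Let $j$ be $n$-critical for an $\eta$-pseudo-orbit $(x_k)$, with window $[a,b]$. Let $(y_k)$ be an $\eta$-pseudo-orbit with $\dist(x_i,y_i)\le\eta$ for some $i\in[a,b]$. Then $\dist(x_k,y_k)\le Cn^2\eta$ for all $k\in[a,b]$, and $j$ is $(n/2)$-critical for $(y_k)$.
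\end{lem}

\begin{proof}
By minimality of the window, $\sum_{k=a}^b|v_k|^{-2}\le Cn$. Hence $b-a\le Cn$, and $cn^{-1/2}\le|v_k|\le3$ on the window. By \eqref{eq:triangular}, every product of consecutive maps $A_k$ in the window has norm at most $Cn$.

The vectors $z_k=\exp_{x_k}^{-1}y_k$ satisfy $z_{k+1}=A_kz_k+O(\eta+|z_k|^2)$. Starting at $i$ and summing at most $Cn$ errors, we get $|z_k|\le Cn^2\eta$ by induction in both directions. The quadratic terms are negligible because $n^4\eta$ is small.

The linear maps along the two pseudo-orbits thus differ by at most $Cn^2\eta$. Let $v'$ be the solution along $(y_k)$ with $v'_j=v_j$. The same summation gives $|v_k'-v_k|\le Cn^4\eta\le Cn^{-2}$ on the window. So $|v_k'|\le2+2/n$ there, and both sums are at least $n/2$.
\end{proof}

The second lemma says that the absence of critical indices gives hyperbolicity with polynomial constants.

\begin{lem}\label{lem:green}
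Suppose that no index of $(x_k)$ is $n$-critical. Then there are solutions $v^s,v^u$ such that, for all $k\le l$,
\begin{equation}\label{eq:dichotomy}
\frac{|v^s_l|}{|v^s_k|},\ \frac{|v^u_k|}{|v^u_l|}\le Cn^{1/2}\,2^{-(l-k)/(5n)},\qquad|\sin\angle(v^s_k,v^u_k)|\ge cn^{-2}.
\end{equation}
The operator $(z_k)\mapsto(z_{k+1}-A_kz_k)$ on bounded sequences has an inverse of norm at most $Cn^{7/2}$.
\end{lem}

\begin{proof}
From any index, every solution at least doubles within $5n$ steps in one of the two directions. This property passes to limits of shifts of $(A_k)$ and excludes bounded solutions. An $SL(2,\R)$ cocycle over a compact base with no bounded solution is uniformly hyperbolic \cite{DFLY}. So stable and unstable solutions $v^s,v^u$ exist, and it remains to estimate them.

Call $j$ a \emph{record} if $|v^s_j|\ge|v^s_k|$ for all $k\ge j$. There are arbitrarily large records. Given a record $j$, let $j'<j$ be the largest index with $|v^s_{j'}|>2|v^s_j|$. Then $j'$ is a record, and $|v^s_{j'}|\le C|v^s_j|$. The forward half of the criticality condition holds at $j$, so the backward half must fail:
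\[
\sum_{j'<k<j}|v^s_k|^{-2}<n\,|v^s_j|^{-2}.
\]
Thus $j-j'\le5n$, and $n^{-1/2}|v^s_j|\le|v^s_k|\le2|v^s_j|$ for $j'<k<j$. Iterating gives the bound on $v^s$. The bound on $v^u$ is symmetric.

Normalize $v^s$ so that $v^s_k=(v^u_k)^*+s_kv^u_k$. Then $s_k\to0$ as $k\to\infty$, and $|s_{k+1}-s_k|\le C|v^u_k|^{-2}$ by \eqref{eq:triangular}. Hence
\[
|\cot\angle(v^s_k,v^u_k)|=|s_k|\,|v^u_k|^2\le C\sum_{l\ge k}\frac{|v^u_k|^2}{|v^u_l|^2}\le Cn^2 .
\]
The inverse operator is obtained by summing stable components over the past and unstable components over the future. By \eqref{eq:dichotomy}, its norm is at most $Cn^2\cdot n^{1/2}\cdot n$.
\end{proof}

\subsection{An isolated critical window}\label{subsec:isolate}

\begin{prop}\label{prop:isolate}
For arbitrarily large $n$, there is a homoclinic orbit $(y_k)$ of $p$ for which $0$ is $(n/2)$-critical, with a window $[a,b]$ satisfying
\[
\dist(y_k,y_i)>n^{-37}\qquad\text{for all }k\in[a,b]\text{ and all }i\in\Z\setminus\{k\}.
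\]
\end{prop}

\begin{proof}
\noindent{\it (A) Choice of the scale.} Suppose that for some $n$ no homoclinic orbit had an $n$-critical index. The uniform bounds \eqref{eq:dichotomy} would then extend to $H(p)$, which would be hyperbolic. On the other hand, the closure of a single homoclinic orbit is hyperbolic, so that orbit has $n$-critical indices only for bounded $n$. Hence, for arbitrarily large $n$, there is a homoclinic orbit $O=(x_k)$ for which $0$ is $n$-critical and no index is $2n$-critical. Moreover $\dist(x_0,\Oc_p)\ge c_0$, with $c_0>0$ independent of $n$.

Consider an $\eta$-pseudo-orbit with $\eta\le n^{-8}$, all of whose points are within $(4n)^{-6}$ of $O$. It has no $4n$-critical index. Otherwise Lemma \ref{lem:stable}, applied to a shift of $O$, would give a $2n$-critical index of $O$. By Lemma \ref{lem:green} and the contraction principle,
\begin{equation}\label{eq:shadow}
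\text{such a pseudo-orbit stays within $n^4\eta$ of a true orbit.}
\end{equation}
Indeed, on the ball of radius $n^4\eta$ the contraction constant is at most $Cn^{7/2}\cdot n^4\eta\le Cn^{-1/2}$.

\smallskip
\noindent{\it (B) The length of a homoclinic orbit.} Choose smooth functions $t^u$ on $W^u(\Oc_p)\setminus\Oc_p$ and $t^s$ on $W^s(\Oc_p)\setminus\Oc_p$ with
\[
t^u\circ f=t^u+1,\qquad t^s\circ f=t^s-1 .
\]
Normalize them so that $\{t^u\le1\}$ and $\{t^s\le1\}$ are disjoint small punctured local manifolds, within $c_0/2$ of $\Oc_p$. The sum $t^u+t^s$ is constant along a homoclinic orbit $y$. We call it the \emph{length} $\ell(y)$, and note that $\ell(y)\ge0$.

Suppose that we delete $q$ terms of $y$, none of them in $\{t^u\le0\}$ or $\{t^s\le0\}$, and that the resulting sequence is shadowed within $\eta'\ll1$. The shadowing orbit $y'$ has both tails near $\Oc_p$, so it is homoclinic. Comparing the last points in $\{t^u\le0\}$ and the first points in $\{t^s\le0\}$ with their shadows, we find
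\begin{equation}\label{eq:length}
\ell(y')=\ell(y)-q+O(\eta').
\end{equation}

\smallskip
\noindent{\it (C) A minimization problem.} For a homoclinic orbit $y=(y_k)$, define
\[
\Delta(y)=\max\Big\{\dist(y_0,x_0),\ \sup_k\dist(y_k,O)\Big\},\qquad\Psi(y)=\ell(y)+n^{29}\Delta(y).
\]
We first bound $\inf\Psi$. Partition $M$ into at most $Cn^{22}$ cells of diameter $cn^{-11}$. Consider the finite part of $O$ between the tail $\{t^u\le0\}$ and $x_0$, and the finite part between $x_0$ and the tail $\{t^s\le0\}$. In each part, erase the loops between the first and last visits to each cell, in chronological order. We keep $x_0$ and both tails. The result is an $n^{-11}$-pseudo-orbit with at most $Cn^{22}$ terms outside the tails. By \eqref{eq:shadow} and \eqref{eq:length}, it is shadowed by a homoclinic orbit with $\Delta\le n^{-7}$ and $\ell\le Cn^{22}$. Thus $\inf\Psi\le Cn^{22}$.

Choose $y$ with $\Psi(y)<\inf\Psi+1/2$. Then $\Delta(y)\le Cn^{-7}$. By Lemma \ref{lem:stable}, the index $0$ is $(n/2)$-critical for $y$. We claim that
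\begin{equation}\label{eq:noreturn}
\dist(y_q,y_0)>n^{-34}\qquad\text{for all }q\neq0 .
\end{equation}
If this fails for some $q$, delete $y_q$ and the terms strictly between $y_0$ and $y_q$. None of them is in a tail, because $y_0$ and $y_q$ are far from $\Oc_p$. We get a $Cn^{-34}$-pseudo-orbit to which \eqref{eq:shadow} applies. Its shadow $y'$ has $\ell(y')\le\ell(y)-1+O(n^{-30})$ and $\Delta(y')\le\Delta(y)+Cn^{-30}$. Then $\Psi(y')\le\Psi(y)-1+C/n<\inf\Psi$, which is absurd.

\smallskip
\noindent{\it (D) Isolation of the window.} Let $[a,b]$ be a window for $y$. Suppose that $\dist(y_k,y_{k+q})\le n^{-37}$ for some $k\in[a,b]$ and $q\ne0$. Lemma \ref{lem:stable}, applied to $y$ and its shift by $q$, gives $\dist(y_0,y_q)\le Cn^{-35}$. This contradicts \eqref{eq:noreturn}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}\label{subsec:proofC}

Take $(y_k)$, $[a,b]$ and the corresponding solution $v$ from Proposition \ref{prop:isolate}. Give the line spanned by $v_k^*+sv_k$ the coordinate $s$, and give the line of $v_k$ the coordinate $\infty$. By \eqref{eq:triangular}, the map $A_k$ acts on this coordinate by a translation. The shear
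\[
w\mapsto w+\kappa\,(\hat v_k\wedge w)\,\hat v_k,\qquad\hat v_k=v_k/|v_k|,
\]
acts as the translation $s\mapsto s+\kappa|v_k|^{-2}$.

Insert these shears at all times $a\le k<0$, with a common value $\kappa=\pm n^{-1/2}$. Their total translation has size at least $n^{1/2}/2$. For one of the two signs, the tangent of $W^u(\Oc_p)$ at $y_a$ therefore arrives at $y_0$ with $|s|\ge n^{1/2}/2$. It is then within an angle $2n^{-1/2}$ of $v_0$. In the same way, shears at the times $0<k\le b$ bring the pullback of the tangent of $W^s(\Oc_p)$ at $y_{b+1}$ within $2n^{-1/2}$ of $v_0$. A rotation at $y_0$ by at most $4n^{-1/2}$ sends the first line onto the second.

Each of these linear maps is $O(n^{-1/2})$-close to the identity. By cutting off a quadratic Hamiltonian, we realize it as the derivative at $y_k$ of a smooth area-preserving map that fixes $y_k$ and is supported in the ball of radius $n^{-37}/3$ about $y_k$. These balls are disjoint, and they miss the rest of the orbit and $\Oc_p$. The product $\phi$ of the local maps satisfies
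\[
\|\phi-\Id\|_{C^{1+\a}}\le Cn^{-1/2+37\a},
\]
which tends to $0$ when $\a\le1/100$. For $f\circ\phi$, the sequence $(y_k)$ is still a homoclinic orbit of $p$, and it is now an orbit of tangency. \qed

\section{The generic dichotomy}\label{sec:final}

Theorem \ref{thm:C} concerns smooth maps, whereas a generic element of $\Dc^\a$ is not smooth. We bridge this gap in \S\ref{subsec:away} and conclude in \S\ref{subsec:proofA}.

\medskip
{\it Throughout \S\ref{sec:final}, we assume $0<\a\le1/100$.}

\subsection{Homoclinic classes away from tangencies}\label{subsec:away}

\begin{lem}\label{lem:away}
Let $\Vc\subset\Dc^\a$ be an open set carrying a continuously varying saddle $p$. Suppose that no smooth map in $\Vc$ has a homoclinic tangency for $p$. Then $H(p)$ is uniformly hyperbolic on an open and dense subset of $\Vc$.
\end{lem}

\begin{proof}
The hypothesis passes to open subsets, so it is enough to find one nonempty open set on which $H(p)$ is hyperbolic.

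Call a stable or unstable branch of $\Oc_p$ \emph{occupied} if it contains a transverse homoclinic point. There are finitely many branches, and occupation persists under perturbation. Shrink $\Vc$ around a map for which the number of occupied branches is maximal. The set of occupied branches is then constant on $\Vc$. We may also assume that each occupied branch meets a \emph{reference} transverse homoclinic orbit that continues throughout $\Vc$.

Fix a smooth $f_0\in\Vc$. By Theorem \ref{thm:C}, its class $H(p)$ is hyperbolic. Choose a compact neighborhood $V$ of this class whose maximal invariant set is hyperbolic for all maps $C^1$-close to $f_0$. Let $f_1$ be smooth and close to $f_0$ in $\Dc^\a$. In a Weinstein chart, $f_1\circ f_0^{-1}$ is given by a $C^{1+\a}$-small closed one-form. Scaling this form gives a smooth path $(f_t)_{0\le t\le1}$ of smooth maps that stays close to $f_0$.

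We claim that every homoclinic point $z_1$ of $f_1$ continues to a homoclinic point $z_t$ of $f_t$ for all $t\in[0,1]$. As there are no tangencies, homoclinic points have unique local continuations. So we only need to exclude that $z_t$ leaves every compact part of its stable or unstable branch. Both branches are occupied, and each is cut into compact intervals by a reference orbit. If $z_t$ ever lies on that orbit, then by uniqueness it always does. Otherwise it stays in one interval. This proves the claim.

The point $z_0$ lies in the hyperbolic set $H(p)$ of $f_0$. By uniqueness, $z_t$ is its continuation given by the structural stability of that set. Hence $z_1\in V$, provided that $f_1$ is close enough to $f_0$, independently of $z_1$.

Finally, let $g\in\Dc^\a$ be close to $f_0$. Each of its transverse homoclinic points is a limit of homoclinic points of smooth maps, so it lies in $V$. Thus the class $H(p)$ of $g$ is an invariant subset of $V$, and it is hyperbolic.
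\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}\label{subsec:proofA}

Let $\Uc_i,p_i,\Tc_i$ be as in \S\ref{subsec:proofB}. By Lemma \ref{lem:away}, the class $H(p_i)$ is hyperbolic on $\Uc_i\setminus\Tc_i$ outside a nowhere dense set. Remove these countably many sets from the residual set of Theorem \ref{thm:B}, and let $f$ belong to what remains.

Suppose that $h(f)>0$. By (P1) and (P2), there is a Pesin component $\Lambda$ related to a saddle $p_i$, with $\Lambda\subset H(p_i)$ up to a null set. By Theorem \ref{thm:B} we have $f\notin\Tc_i$. So $H(p_i)$ is a compact hyperbolic set of positive area. For a $C^{1+\a}$ volume-preserving diffeomorphism of a connected manifold, such a set is the whole manifold \cite[Appendix]{BV}. Hence $f$ is Anosov. \qed

\appendix
\section{Matching two line fields on most of a square}

\begin{lem}\label{lem:lusin}
Let $0<\a<\b<1$, and let $U\subset\R^2$ be a square of sufficiently small side $\delta$. Let $\vartheta^\pm:U\to\R$ satisfy $|\vartheta^\pm|\le\delta^\b$ and $|\vartheta^\pm(z)-\vartheta^\pm(w)|\le|z-w|^\b$. For every $\eta>0$, there are a smooth area-preserving diffeomorphism $\phi$ supported in the interior of $U$ and a set $E\subset U$ of area at least $0.9\,\delta^2$ such that:
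\begin{itemize}
\item[(a)] $\|\phi-\Id\|_{C^{1+\a}}\le C\delta^{\b-\a}$, where $C$ depends only on $\a$ and $\b$;
\item[(b)] for $z\in E$, the map $D\phi(z)$ is a rotation by an angle within $\eta$ of $\vartheta^+(\phi z)-\vartheta^-(z)$.
\end{itemize}
\end{lem}

\begin{proof}
Put $\mu_k=\frac1{100(k+1)^2}$, $s_0=\delta$ and $s_{k+1}=(1-2\mu_k)s_k/2$. We construct maps $\phi_k$ and families of squares of side $s_k$ with disjoint interiors, starting from $\phi_0=\Id$ and $\{U\}$. We require that, on each square $S$ of generation $k$, the map $\phi_k$ be a rigid motion whose rotation angle $a_S$ satisfies
\begin{equation}\label{eq:defect}
|\vartheta^+(\phi_kz)-\vartheta^-(z)-a_S|\le6s_k^\b\qquad(z\in S).
\end{equation}

Let $z_S$ be the center of $S$, and put $b_S=\vartheta^+(\phi_kz_S)-\vartheta^-(z_S)-a_S$. Write $rS$ for the concentric square scaled by $r$. Multiply the Hamiltonian $b_S|z-z_S|^2/2$ by a cutoff that equals $1$ on $(1-\mu_k)S$ and is supported inside $S$. Let $\psi_S$ be the time-one map. For small $\delta$ we have $s_k^\b\ll\mu_k^2$ for all $k$. Hence $\psi_S$ is the rotation by $b_S$ about $z_S$ on $(1-2\mu_k)S$, and
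\[
\|D\psi_S-I\|\le Cs_k^\b\mu_k^{-2},\qquad\|D^2\psi_S\|\le Cs_k^{\b-1}\mu_k^{-3}.
\]

Set $\phi_{k+1}=\phi_k\circ\psi_S$ on each $S$, and $\phi_{k+1}=\phi_k$ elsewhere. The squares of generation $k+1$ are the quarters of the squares $(1-2\mu_k)S$. On them the rotation angle is $a_S+b_S$. The new error in \eqref{eq:defect} vanishes at $z_S$, so it is at most $2s_k^\b\le6s_{k+1}^\b$. This completes the induction.

Since $\phi_k$ is a rigid motion on each $S$, interpolation gives
\[
\|\phi_{k+1}-\phi_k\|_{C^{1+\a}}\le Cs_k^{\b-\a}\mu_k^{-3}.
\]
These bounds sum to at most $C\delta^{\b-\a}$. The squares of any generation cover a proportion at least $1-4\sum_k\mu_k>0.9$ of $U$. Choose $k$ with $6s_k^\b<\eta$, take $\phi=\phi_k$, and let $E$ be the union of the squares of generation $k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alberti} G. Alberti, \emph{A Lusin type theorem for gradients}, J. Funct. Anal. 100 (1991).

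\bibitem{ACW} A. Avila, S. Crovisier and A. Wilkinson, \emph{Diffeomorphisms with positive metric entropy}, Publ. Math. IH\'ES 124 (2016).

\bibitem{Balogh} Z. Balogh, \emph{Size of characteristic sets and functions with prescribed gradient}, J. Reine Angew. Math. 564 (2003).

\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform Hyperbolicity}, Cambridge University Press, 2007.

\bibitem{BT} P. Berger and D. Turaev, \emph{On Herman's positive entropy conjecture}, Adv. Math. 349 (2019).

\bibitem{Blumenthal} A. Blumenthal, \emph{Statistical properties for compositions of standard maps with increasing coefficient}, Ergodic Theory Dynam. Systems 41 (2021), 981--1024.

\bibitem{Bochi} J. Bochi, \emph{Genericity of zero Lyapunov exponents}, Ergodic Theory Dynam. Systems 22 (2002).

\bibitem{BV} J. Bochi and M. Viana, \emph{Lyapunov exponents: how frequently are dynamical systems hyperbolic?}, in Modern Dynamical Systems and Applications, Cambridge University Press, 2004.

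\bibitem{BoV} C. Bocker-Neto and M. Viana, \emph{Continuity of Lyapunov exponents for random two-dimensional matrices}, Ergodic Theory Dynam. Systems 37 (2017).

\bibitem{BCS} J. Buzzi, S. Crovisier and O. Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. 195 (2022).

\bibitem{DFLY} D. Damanik, J. Fillman, M. Lukic and W. Yessen, \emph{Characterizations of uniform hyperbolicity and spectra of CMV matrices}, Discrete Contin. Dyn. Syst. Ser. S 9 (2016).

\bibitem{Gourmelon} N. Gourmelon, \emph{Generation of homoclinic tangencies by $C^1$-perturbations}, Discrete Contin. Dyn. Syst. 26 (2010).

\bibitem{Herman} M. Herman, \emph{Some open problems in dynamical systems}, Proc. ICM (Berlin, 1998), Vol. II.

\bibitem{Katok79} A. Katok, \emph{Bernoulli diffeomorphisms on surfaces}, Ann. of Math. 110 (1979).

\bibitem{Katok80} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

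\bibitem{LMY} C. Liang, K. Marin and J. Yang, \emph{Lyapunov exponents of partially hyperbolic volume-preserving maps with 2-dimensional center bundle}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).

\bibitem{Mane77} R. Ma\~n\'e, \emph{Quasi-Anosov diffeomorphisms and hyperbolic manifolds}, Trans. Amer. Math. Soc. 229 (1977).

\bibitem{Mane83} R. Ma\~n\'e, \emph{Oseledec's theorem from the generic viewpoint}, Proc. ICM (Warsaw, 1983).

\bibitem{Newhouse} S. Newhouse, \emph{On a differentiable linearization theorem of Philip Hartman}, in Modern Theory of Dynamical Systems, Contemp. Math. 692 (2017).

\bibitem{OpenAI} OpenAI, \emph{Positive metric entropy for the standard map at large parameters}, preprint (September 2026), github.com/openai/math.

\bibitem{Pesin77} Ya. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977).

\bibitem{Pesin07} Ya. Pesin, \emph{Existence and genericity problems for dynamical systems with nonzero Lyapunov exponents}, Regul. Chaotic Dyn. 12 (2007).

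\bibitem{PRH} E. Pujals and F. Rodriguez Hertz, \emph{Critical points for surface diffeomorphisms}, J. Mod. Dyn. 1 (2007).

\bibitem{PS} E. Pujals and M. Sambarino, \emph{Homoclinic tangencies and hyperbolicity for surface diffeomorphisms}, Ann. of Math. 151 (2000).

\bibitem{Slij} S. Slijep\v{c}evi\'c, \emph{Positivity of metric entropy of the standard map at large parameters}, arXiv:2611.09361.

\bibitem{Viana} M. Viana, \emph{Almost all cocycles over any hyperbolic system have nonvanishing Lyapunov exponents}, Ann. of Math. 167 (2008).

\end{thebibliography}

\end{document}
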